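\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ch}{{\mathsf c}}
\newcommand{\sh}{{\mathsf s}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Teim}{Teichm{\"u}ller }

\begin{document}
\title[Pseudo-Anosov classes have infinite order in TQFT]{Every pseudo-Anosov mapping class has infinite order in TQFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a mapping class of a closed surface of genus $g\geq 2$ has a
pseudo-Anosov piece if and only if it has infinite order in one of the quantum
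$SU(2)$ representations. The levels at which the order is infinite then have
positive lower density in every arithmetic progression. This establishes the
$SU(2)$ conjecture of Andersen, Masbaum and Ueno for every mapping class, with such
a set of levels in place of all large levels. The proof rests on an exact linear
relation between traces at different levels. Its coefficients are exponentially
small because a pseudo-Anosov map has no approximate fixed point in \Teim space.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$, with mapping class
group $\Gamma$. We use the Nielsen-Thurston classification in the following form
(see \cite{Th} and \cite{CB}).

\begin{theorem}[Nielsen-Thurston]\label{NT}
Exactly one of the following holds for $\phi\in\Gamma$.
\begin{itemize}
\item[1.] It has finite order.
\item[2.] Some power of $\phi$ is a non-trivial product of powers of Dehn twists
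in disjoint curves.
\item[3.] It has a {\em pseudo-Anosov piece}: some power of $\phi$ preserves an
essential subsurface, possibly $\Sigma$ itself, and is pseudo-Anosov on it.
\end{itemize}
\end{theorem}

Let $\rho_k$ be the quantum $SU(2)$ projective representation of $\Gamma$ at level
$k$. We work in the skein model \cite{BHMV}, which agrees with the gauge theory
construction by \cite{AU}. The sequence $(\rho_k)$ is asymptotically faithful
\cite{A1}, \cite{FWW}. Andersen showed in \cite{A2} how to read off the
Nielsen-Thurston type of $\phi$ from the commutators of $\rho_k(\phi)$ with the
curve operators. The following conjecture, from \cite{AMU} and \cite{A2}, predicts
that the orders of the $\rho_k(\phi)$ already detect pseudo-Anosov pieces.

\begin{conjecture}[AMU]
A mapping class $\phi$ has a pseudo-Anosov piece if and only if $\rho_k(\phi)$ has
infinite order for all large $k$.
\end{conjecture}

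For surfaces with boundary, the conjecture is known for the four-holed sphere
\cite{AMU}, for the one-holed torus \cite{S}, and for various families of mapping
classes, see e.g. \cite{EJ}, \cite{MS} and \cite{DK}. Detcherry and Kalfagianni
\cite{DK} showed that it would follow from the volume conjecture of Chen and Yang
\cite{CY}. The first pseudo-Anosov examples on closed surfaces were found recently
by Detcherry \cite{D}, who treats the derived subgroup of the Johnson kernel at
prime levels. To our knowledge it has been open whether an arbitrary pseudo-Anosov
class has infinite order at even one level. Our main result settles this.

\begin{theorem}\label{Main}
Suppose $\phi\in\Gamma$ has a pseudo-Anosov piece. Then in every infinite
arithmetic progression, the levels $k$ for which $\rho_k(\phi)$ has infinite order
form a set of positive lower density.
\end{theorem}

Dehn twists have finite order at every level. Hence Theorem \ref{Main} and
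asymptotic faithfulness show that the sequence of orders of the $\rho_k(\phi)$
determines which case of Theorem \ref{NT} occurs.
\begin{itemize}
\item[1.] If the orders are bounded, then $\phi$ has finite order.
\item[2.] If they are finite but unbounded, then a power of $\phi$ is a
non-trivial multi-twist.
\item[3.] If one of them is infinite, then $\phi$ has a pseudo-Anosov piece.
\end{itemize}
Theorem \ref{Main} falls short of the conjecture in two respects. We do not obtain
all large levels, and we do not treat $SU(n)$ for $n\geq3$ or the twisted
representations of \cite{A2}.

We deduce Theorem \ref{Main} from a growth estimate for traces. Put $r=k+2$. Write
$\phi$ as a word in Dehn twists, and lift each twist to a unitary operator whose
eigenvalues are roots of unity, as in section \ref{sec2}. The trace of the product
lies in the field of $4r$-th roots of unity. We let $Z_\phi(r,m)$ be its image under
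the Galois automorphism which raises these roots to the power $m$. Up to a phase,
this is a Witten-Reshetikhin-Turaev invariant of the mapping torus of $\phi$.

\begin{theorem}\label{Growth}
Suppose $\phi$ has a pseudo-Anosov piece and that $Z_\phi(r_0,1)\neq0$ for some
$r_0\geq3$. Let $Q$ be a positive integer. Then there are $c>0$, a positive integer
$N$ and positive multiples $t_1,\dots,t_R$ of $Q$ such that
\[\max_{1\leq i\leq R}|Z_\phi(r_0+t_im,m)|\geq e^{cm}\]
for all large $m\equiv1 \pmod N$.
\end{theorem}

The proof does not compute the asymptotics of the traces, and it makes no use of the
hyperbolic structure of the mapping torus. We obtain the trace at the root of unity
attached to $\tau=r/m$ as a residue of a sequence of integrals depending on $\tau$.
These integrals satisfy a recursion whose coefficients are periodic in $\tau$. This
forces a linear relation, which expresses the trace at $r_0/m$ through the traces at
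$r_0/m+t_i$. The coefficients of the relation are as small as the integrals are at
$\tau=r_0/m$. As $\tau\to0$ the integrals are oscillatory, and their stationary
points would be fixed points of $\phi$ in \Teim space. So the coefficients are
exponentially small, and one of the other traces must be exponentially large.

Several ingredients have their origin in earlier work. Relations between quantum
invariants at $\tau$ and at its modular transforms are the subject of quantum
modularity \cite{Z}, \cite{GZ}; see \cite{W} for a closed hyperbolic example.
Garoufalidis and Kashaev \cite{GK} evaluated state integrals at rational $\tau$ as
finite sums. Our integrals are modelled on quantum \Teim theory, and the conditions
on our contours are a degenerate form of the angle structures of \cite{AK}. The
classical limit of the relevant $6j$-symbol is known to generate the change of
Fenchel-Nielsen coordinates \cite{TV}, \cite{LMSWY}, and the quadratic equation for
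its critical points goes back to \cite{MY}. We prove the versions of these facts
that we need.

The plan of the paper is the following. In section \ref{sec2} we write the trace as a
combination of sums of a standard form. In section \ref{sec3} we prove the linear
relation for such sums, under a non-stationarity hypothesis. In section \ref{sec4} we
verify this hypothesis when $\phi$ has a pseudo-Anosov piece. Theorems \ref{Main} and
\ref{Growth} are proved in section \ref{sec5}. The last section carries the result
over to the $SO(3)$ theory and to surfaces with boundary.

\section{The skein theory construction of the quantum $SU(2)$ representations}\label{sec2}

We write $e(x)=\exp(2\pi ix)$. For a positive odd integer $m$ prime to $r$ we put
\[\tau=r/m,\qquad \{n\}=2\sin(\pi n/\tau),\qquad \{n\}!=\{1\}\{2\}\cdots\{n\}.\]
For the moment we take $m=1$.

Realize $\Sigma$ as the double of a disc $D$ with $g$ holes, and let $\iota$ be the
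reflection. A system of arcs cutting $D$ into hexagons doubles to a pants
decomposition. The space of $\rho_k$ has an orthonormal basis indexed by the
admissible colorings of this decomposition \cite{BHMV}, so its dimension is at most
$r^{3g-3}$. Admissibility means that if $a,b,c$ are the colors around a pair of pants
and $T=(a+b+c)/2$, then $T-a$, $T-b$, $T-c$ and $T+1$ are integers in $[0,r-1]$. We
let
\[\Delta(a,b,c)=\left(\frac{\{T-a\}!\,\{T-b\}!\,\{T-c\}!}{\{T+1\}!}\right)^{1/2}.\]
The Dehn twist in a curve of the decomposition acts diagonally, by
$(-1)^ae(a(a+2)/4\tau)$, where $a$ is the color of the curve. We need two changes of
basis. In both formulas, $z$ runs over the integers for which all arguments of
factorials lie in $[0,r-1]$.

An {\em $F$-move} flips an arc which separates two different hexagons. It takes place
in a four-holed sphere. Number the old curve $3$, the new curve $6$ and the boundary
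curves $1,2,4,5$, so that the pairs of pants involved are $(1,2,3)$, $(3,4,5)$,
$(1,5,6)$ and $(2,4,6)$. Let $T_1,\dots,T_4$ be their half sums of colors and
$\Delta_1,\dots,\Delta_4$ their factors. Put
\[Q_1=\tfrac{a_1+a_2+a_4+a_5}2,\qquad Q_2=\tfrac{a_1+a_4+a_3+a_6}2,\qquad
Q_3=\tfrac{a_2+a_5+a_3+a_6}2.\]
By \cite{KL}, the matrix of the move is
\begin{equation}\label{F}
(-1)^{a_6+T_3+T_4}\sqrt{\{a_3+1\}\{a_6+1\}}\,\Delta_1\Delta_2\Delta_3\Delta_4
\sum_z\frac{(-1)^z\{z+1\}!}{\prod_i\{z-T_i\}!\prod_j\{Q_j-z\}!}.
\end{equation}

An {\em $S$-move} takes place in the one-holed torus around an arc which has the same
hexagon on both sides. It replaces the double of the arc, with color $a$, by the
boundary circle of $D$ contained in this torus, with color $b$. If the boundary of
the torus has color $2p$, we use the real orthogonal matrix
\begin{equation}\label{S}
(-1)^a\sqrt{\tfrac{\{a+1\}\{b+1\}}{2r}}\,\frac{\Delta(a,a,2p)}{\Delta(b,b,2p)\{p\}!}
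\sum_z\frac{\{z+p\}!\,\{a-z\}!}{\{z\}!\,\{a-p-z\}!}\,
e\Big(\tfrac{(b+1)(a-p-2z)}{2\tau}\Big).
\end{equation}
We only need that this matrix diagonalizes the curve operator of the new curve, with
eigenvalues $-2\cos(\pi(b+1)/r)$, and hence also its Dehn twist. That operator is
symmetric and tridiagonal, with zero diagonal and with the square root of
$\{a-p\}\{a+p+1\}/(\{a\}\{a+1\})$ in position $(a-1,a)$; see \cite{MP}. The sum in
(\ref{S}) is a multiple of the Rogers polynomial of degree $a-p$ with parameters
$q=e(1/r)$ and $q^{p+1}$. The claim therefore follows from the three term recursion
and the orthogonality relation for these polynomials \cite[\S7.4]{GR}. In the latter,
the integral may be replaced by the mean over the $2r$-th roots of unity, since the
integrand is a trigonometric polynomial of degree less than $2r$. Compare \cite{Ki}.

Lickorish's generators of $\Gamma$ are twists in doubles of arcs and in boundary
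circles of $D$, and any two arc systems are related by flips \cite{H}. So each
generator is conjugated to a diagonal twist by $F$-moves followed by at most one
$S$-move. A word for $\phi$ thus gives a cyclic sequence of moves and diagonal twists.
We call the inverse of an $S$-move an $S$-move as well. Inserting cancelling pairs of
moves, we arrange that every curve is replaced at some time. By a curve, or a pair of
pants, {\em of the sequence} we mean one occurrence of it, from the move which creates
it to the move which removes it.

Each curve of the sequence receives the factor $\sqrt{\{a+1\}}$ twice. Each pair of
pants receives $\Delta$ twice or $\Delta^{-1}$ twice. Hence the square roots disappear
from the trace, and we may apply the Galois automorphism term by term. For
$m\equiv1\pmod4$ we get
\begin{equation}\label{trace}
Z_\phi(r,m)=(2r)^{-s}\sum\pm\prod_{\rm curves}\{a+1\}\,e\big(\tfrac{fa(a+2)}{4\tau}\big)
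\prod_{S\text{-moves}}e\big(\tfrac{(b+1)(a-p-2z)}{2\tau}\big)\prod_j\{n_j\}!^{\pm1}.
\end{equation}
Here $2s$ is the number of $S$-moves and $f$ is the signed number of twists in a
curve. The sum is over a color for each curve and an index $z$ for each move. The
$n_j$ list the arguments of all factorials, without any cancellation. Conversely, the
colors and indices are integral affine functions of the $n_j$, and the sign is $-1$ to
the power of such a function. The terms correspond exactly to the integer points with
$0\leq n_j\leq r-1$ in an affine subspace which does not depend on $r$.

\begin{definition}
A {\em datum} $\D$ consists of a finite set $J$, divided into {\em regular},
{\em singular} and {\em free} indices, a quadratic polynomial $\Theta$ on $\R^J$ with
rational coefficients, vectors $d,\epsilon,\alpha\in{\mathbb Q}^J$, and a sign
$\varsigma_j$ for each singular index. We require
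\[\begin{array}{lll}
\epsilon_j=0,\ \alpha_j=\frac12, & \partial_j\Theta(\alpha)=0 & \text{for $j$ regular},\\[2pt]
\epsilon_j=0,\ \alpha_j=0, & \partial_j\Theta(\alpha)=-\varsigma_j/4 & \text{for $j$ singular},\\[2pt]
\epsilon_j<\alpha_j<\epsilon_j+1, & \partial_j\Theta(\alpha)=0 & \text{for $j$ free}.
\end{array}\]
Its sum is
\[Z_\D(r,m)=\sum_{x\in\epsilon+\{1,\dots,r\}^J}e\big(\Theta(x)/\tau+d\cdot x\big)
\prod_{j\text{ not free}}\tau^{-1/2}\{x_j-1\}!.\]
\end{definition}

\begin{proposition}\label{Data}
There are finitely many data $\D$, constants $\kappa_\D$ and $C$, and an integer $N$,
such that for all $m\equiv1\pmod N$ prime to $r$ we have
\[Z_\phi(r,m)=\kappa(r,m)\sum_\D\kappa_\D Z_\D(r,m),\qquad
(rm)^{-C}\leq|\kappa(r,m)|\leq(rm)^C.\]
\end{proposition}

\begin{proof}
Expand each factor $\{a+1\}=-i\sum_{\sigma=\pm1}\sigma e(\sigma(a+1)/2\tau)$ in
(\ref{trace}), and fix a sign $\sigma$ for each curve. The exponentials combine to
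$e(G/\tau)$, where
\[G=\sum_{\rm curves}\Big(\frac{\sigma(a+1)}2+\frac{fa(a+2)}4\Big)
+\sum_{S\text{-moves}}\frac{(b+1)(a-p-2z)}2.\]
We view $G$ as a polynomial in the $n_j$, with coefficients in $\frac14\Z$.

As $m$ is odd, $\{n\}!\{r-1-n\}!=\{r-1\}!$, and this number has modulus $r$. So we put
$x_j=n_j+1$ for a factorial in the numerator and $x_j=r-n_j$ for one in the
denominator. Up to a factor which goes into $\kappa$, all factorials become
$\tau^{-1/2}\{x_j-1\}!$ with $1\leq x_j\leq r$. Write $n=n^0(x)+r\nu$, where $\nu$ is
the indicator vector of the denominators. Since $r/\tau=m\equiv1\pmod4$, the product
of $e(G(n)/\tau)$ and the sign equals $e(G(n^0(x))/\tau+d\cdot x)$, times a constant,
times a phase which depends on $r$ but not on $x$ or the signs $\sigma$. Choose
integral equations for the affine subspace, and write them as $L(x)+r\nu'=0$ with
$L$ affine and independent of $r$.

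From now on we regard the colors and indices as functions on the subspace $L=0$,
through $n=n^0(x)$. We choose a point $\alpha$ of this subspace by giving every color
the value $-1$ and choosing the indices as below. All $\alpha_j$ will be $\frac12$ or
$0$, and we call $j$ regular or singular accordingly. The factorials in $\Delta$, and
the factor $\{p\}!$ in (\ref{S}), are regular. We claim that there are signs
$\varsigma_j$ with
\begin{equation}\label{taut}
dG=-\tfrac14\sum_{j\text{ singular}}\varsigma_j\,dx_j\qquad\text{at $\alpha$, on the subspace }L=0.
\end{equation}
At $\alpha$ we have
$dG=\sum_{\rm curves}\frac\sigma2\,da-\sum_{S\text{-moves}}(\frac14+z)\,db$. We give
half of the term of each curve to the move which creates it and half to the move
which removes it, and treat each move separately.

For an $F$-move with $\sigma_3=\sigma_6$ we take $z=-2$. The singular variables are
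$z+2$, $z-Q_1$, $z-Q_2$, $z-Q_3$. The first two minus the last two have differential
$da_3+da_6$. If $\sigma_3=-\sigma_6$ we take $z=-\frac32$. The singular variables are
the $T_i-z$, and the first two minus the last two have differential $da_3-da_6$. In
both cases (\ref{taut}) holds if we give the first two variables the sign $-\sigma_3$
and the last two the sign $\sigma_3$.

For an $S$-move we take $z=0$ if $\sigma_b=1$, and $z=-\frac12$ if $\sigma_b=-1$. This
cancels the terms in $db$. The singular variables are $a-z+1$ and $-z$ in the first
case, and $z+p+1$ and $z+p-a$ in the second. Their difference is $a+1$, so we give
them the signs $-\sigma_a$ and $\sigma_a$. This proves the claim.

Now introduce one free variable $\lambda_i$ for each equation, and put
\[\Theta(x,\lambda)=G(n^0(x))+\lambda\cdot L(x).\]
By (\ref{taut}) there is a rational $\lambda^0$ such that the conditions on
$\nabla\Theta$ hold at $(\alpha,\lambda^0)$. Choose an integer $N_0$ such that all
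components of $L(x)+r\nu'$ are less than $N_0r$ in modulus, for all $r$ and all
$x\in[1,r]^{\#\{j\}}$. Suppose $m$ is prime to $N_0r$ and $w$ is an integer with
$|w|<N_0r$. Then the mean of $e(\lambda_iw/\tau)$ over
$\lambda_i=\lambda_i^0+(h-\frac12)/N_0$, $1\leq h\leq N_0r$, is $1$ if $w=0$ and $0$
otherwise. We use this to impose the equations. The range of $\lambda_i$ is a union of
$N_0$ sets $\epsilon+\{1,\dots,r\}$ with $\epsilon<\lambda_i^0<\epsilon+1$. On each
product of such sets, the factor $e(\lambda\cdot r\nu'/\tau)=e(m\lambda\cdot\nu')$ is a
constant. It is independent of $m$ when $m\equiv1\pmod N$, for a suitable multiple $N$
of $4N_0$.
\end{proof}

\section{State integrals and their asymptotic decay}\label{sec3}

Let $\Theta_2$ be the homogeneous quadratic part of $\Theta$. For $y\in\R^J$ we put
$p_j(y)=2\partial_j\Theta_2(y)$. Define curves $\Lambda_j$ in the $(y,p)$-plane by
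\[\begin{array}{ll}
p=\log(2\cosh y) & \text{for $j$ regular},\\
p=\log|2\sinh y|,\quad \varsigma_jy>0 & \text{for $j$ singular},\\
p=0 & \text{for $j$ free}.
\end{array}\]

\begin{definition}
A datum is {\em non-stationary} if there is $\delta>0$ such that, for every
$y\in\R^J$, some point $(y_j,p_j(y))$ has distance at least $\delta$ from $\Lambda_j$.
\end{definition}

\begin{theorem}\label{Relation}
Given finitely many non-stationary data and a positive integer $Q$, there are
$c,X_0>0$, positive multiples $t_1,\dots,t_R$ of $Q$, and functions $c_i$ on $(0,X_0)$
with $|c_i(X)|\leq e^{-c/X}$, such that
\[Z_\D(r,m)=\sum_{i=1}^Rc_i(r/m)\,Z_\D(r+t_im,m)\]
for each of the data, whenever $m$ is odd, prime to $r$, and $r/m<X_0$.
\end{theorem}

The proof occupies this section. Let $\psi$ be the double sine function with periods
$1$ and $\tau$; see \cite{R} for the following facts. It is meromorphic in $x$ and in
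$\tau\notin(-\infty,0]$, with poles at $x\in-\Z_{\geq0}-\Z_{\geq0}\tau$. It is real
when $x$ and $\tau$ are real, and
\[\psi(x+1)=2\sin(\pi x/\tau)\psi(x),\qquad \psi(x+\tau)=2\sin(\pi x)\psi(x),\]
\[\psi(x)\psi(1+\tau-x)=1,\qquad \psi(1)=\tau^{-1/2}.\]
In particular $\psi(n)=\tau^{-1/2}\{n-1\}!$. Finally,
$\psi(x)\exp(\pm\pi i(x^2-(1+\tau)x)/2\tau)$ is bounded as $\Im x\to\pm\infty$ in a
sector around the imaginary axis, locally uniformly for $\tau$ near the positive axis.

Fix a datum and a large even integer $M$. For $K\geq0$ define
\[\frac1{\varrho_{j,K}(x)}=\prod_{h=0}^{2K+1}2\sin\pi(x-\epsilon_j-h\tau)\;
\prod_{\mu=1}^M\prod_{h=0}^K2\sin\pi(x-\alpha_j+\tfrac12-i\mu-h\tau)\]
and
\[F_K(x)=e\big(\Theta(x)/\tau+d\cdot x\big)\prod_{j\text{ not free}}\psi(x_j)\prod_j\varrho_{j,K}(x_j).\]
The poles of $\varrho_{j,K}$ have the form $x_0+h\tau+\nu$, where $\nu\in\Z$ and $x_0$
is $\epsilon_j$ or $\alpha_j-\frac12+i\mu$. We call them {\em left} poles if
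$\nu\leq0$ and {\em right} poles if $\nu\geq1$. The poles of $\psi$ count as left
poles. For $\beta\in\Z^J$ we put
\[I_K(\tau)=\int e(\beta\cdot x)F_K(x)\,dx.\]
Each $x_j$ runs upwards along a contour which is vertical at infinity and separates
the left poles from the right poles. For irrational $\tau>0$ such a contour exists in
the strip $|\Re x_j-\alpha_j|\leq(2K+2)\tau$.

To see that this converges, suppose $\tau>0$ and $|\Re x_j-\alpha_j|\leq B\tau$ for all
$j$. By the conditions on $\nabla\Theta(\alpha)$, the only growth of $e(\Theta/\tau)$
at a rate of order $1/\tau$ is $\exp(\pi\varsigma_j\Im x_j/2\tau)$ in the singular
variables. This is cancelled by the decay of $\psi(x_j)$. So, away from the poles,
\begin{equation}\label{conv}
F_K(x)=O\Big(\exp\Big(\big(C(B+1)-\pi MK\big)\sum_j|\Im x_j|\Big)\Big),
\end{equation}
where $C$ depends only on the datum. We fix $M$ so large that the factors
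$\varrho_{j,K}$ dominate this and the similar error terms in Proposition \ref{Decay}.
Then $I_K(\tau)$ converges for all $\tau>0$ as above, once $K$ exceeds a bound
independent of $\tau$.

The function $I_K$ extends meromorphically to a neighborhood of $(0,\infty)$. Indeed,
for complex $\tau$ near $\tau_0>0$ we take the ends of the contours parallel to
$i\sqrt\tau\,\R$. Then $\Theta_2(x)/\tau$ is real up to linear terms, and the
exponential decay persists. If some right poles collide with left poles at $\tau_0$,
we move the contours past these finitely many right poles. They are simple for $\tau$
near $\tau_0$ and different from it, and their residues are meromorphic in $\tau$.

\begin{proposition}\label{Recursion}
There are $\beta\in\Z^J$, an integer $N$, and Laurent polynomials $P_i$ in two
variables, not all zero, such that for all large $K$
\[\sum_iP_i(w,w^K)\,I_{K+i}(\tau)=0,\qquad w=e(\tau/N).\]
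\end{proposition}

\begin{proof}
We use the counting argument of Wilf and Zeilberger \cite{WZ}. For $0\leq i\leq H$ and
$h\in\{0,\dots,H\}^J$ consider the ratio $F_{K+i}(x+h\tau)/F_K(x)$. We have
$\Theta(x+h\tau)/\tau=\Theta(x)/\tau+\nabla\Theta(x)\cdot h+\tau\Theta_2(h)$. Hence, for
a suitable even $N$, each ratio is a rational function of the $e(x_j/N)$, with
coefficients in $\bC(w,w^K)$. Here we treat $w$ and $w^K$ as independent variables.
The ratios have a common denominator, and over it all numerators have degree $O(H)$ in
each $e(x_j/N)$. So these $(H+1)^{|J|+1}$ ratios lie in a space of dimension
$O(H^{|J|})$. For large $H$ we get a non-trivial relation
\[\sum_{i,h}P_{i,h}(w,w^K)\,F_{K+i}(x+h\tau)=0.\]

For irrational $\tau$, no left pole of one term is a right pole of another. Thus the
terms have a common contour, which lies in the strips with $B=2K+3H+2$. By
(\ref{conv}) we may multiply by $e(\beta\cdot x)$ and integrate term by term, for
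large $K$. This gives the proposition with
$P_i=\sum_hP_{i,h}w^{-N\beta\cdot h}$. A non-zero polynomial does not vanish at all
the points $(w^{-N\beta_j})_{j\in J}$, so some $\beta$ makes some $P_i$ non-zero.
\end{proof}

We fix this $\beta$ from now on.

\begin{proposition}\label{Pinch}
Let $m=2K+1$ be large and prime to $r$. Then
\[\lim_{\tau\to r/m}(\tau-r/m)^{|J|}I_K(\tau)=\kappa\,Z_\D(r,m),\]
where $\kappa\neq0$ depends only on the datum, on $m$, and on $r/m$ modulo $2$.
\end{proposition}

\begin{proof}
At $\tau=r/m$ the only collisions are between the right poles $\epsilon_j+\nu$,
$1\leq\nu\leq r$, and the left poles $\epsilon_j+m\tau+\nu-r$. Move every contour past
these right poles. The function $\varrho_{j,K}$ has period $1$, because it has an even
number of factors. So its residue at $\epsilon_j+\nu$ does not depend on $\nu$. This
residue has period $2$ in $\tau$, and it has a simple pole at $r/m$, coming from the
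factor with $h=m$. The integrals along the new contours are holomorphic at $r/m$.
Hence the pole of order $|J|$ comes from taking residues in all the variables. Since
$e(\beta\cdot x)$ is constant on $\epsilon+\Z^J$, the result follows.
\end{proof}

\begin{proposition}\label{Decay}
If the datum is non-stationary, then for each large $K$ there is $c>0$ such that
$|I_K(\tau)|\leq e^{-c/\tau}$ for all small $\tau>0$.
\end{proposition}

\begin{proof}
Fix a small $\eta>0$. Let $g_j(s,y)=\log|2\sin(\pi(\alpha_j+s)+iy)|$ if $j$ is not
free, and let $g_j=0$ otherwise. Let $g_j^+(y)$ and $g_j^-(y)$ be the maximum and
minimum of $g_j(s,y)$ over $|s|\leq\eta$. Put $\chi(s)=\min(1,\max(0,s))$ and
\[v_j(y)=\eta\,\chi\big(p_j(y)-g_j^+(y_j)\big)-\eta\,\chi\big(g_j^-(y_j)-p_j(y)\big)\chi_j,\]
where $\chi_j=\chi(|y_j|/\eta-1)$ for singular $j$ and $\chi_j=1$ otherwise. The $v_j$
are Lipschitz functions on $\R^J$. We integrate over
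\[x_j=\alpha_j+(2K+2)\tau+v_j(y)+iy_j/\pi,\qquad y\in\R^J.\]
With $v=0$ this is a permitted contour for small $\tau$. Scaling $v$ to zero crosses
no poles, because $v_j\geq0$ when $j$ is singular and $|y_j|\leq\eta$. The estimates
below hold throughout this homotopy, so Stokes' theorem applies.

The functional equations give $|\psi(x)|^2=(2\cosh\pi\Im x)^{\pm1}$ on the lines
$\Re x=\frac12+\tau$ and $\Re x=\frac12$. By the three lines theorem,
$|\psi(x)|\leq2e^{\pi|\Im x|}$ between them. We move $x_j$ into this strip by steps of
length $\tau$ and compare the resulting sum with an integral. This gives
\[\log|\psi(x_j)|\leq\frac1\tau\int_{1/2}^{\alpha_j+v_j}\log|2\sin(\pi s+iy_j)|\,ds
+C(K+1)|y_j|+O(\log\tau^{-1}),\]
with $C$ an absolute constant. The integral from $\frac12$ to $0$ is $-|y_j|/2$. Also
$\Im\Theta(x)=\nabla\Theta(\Re x)\cdot\Im x$ exactly. By the choice of $M$, the
integrand is therefore bounded, for large $K$, by a power of $\tau^{-1}$ times
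$\exp(E(y)/\tau-\sum|y_j|)$, where
\[E(y)=\sum_j\int_0^{v_j}\big(g_j(s,y_j)-p_j(y)\big)\,ds
-\frac12\sum_{j\text{ singular}}(|y_j|-\varsigma_jy_j).\]
By the choice of $v_j$, the $j$-th integral is at most $-v_j^2/\eta$.

It remains to show that $E\leq-\eta^3$ everywhere. Suppose $E(y)>-\eta^3$. Then
$|v_j|<\eta^2$ for all $j$, and $\varsigma_jy_j>-\eta^3$ for singular $j$. If $j$ is
not singular, or if $|y_j|\geq\sqrt\eta$, we get
$g_j^--\eta\leq p_j\leq g_j^++\eta$ and $g_j^+-g_j^-=O(\eta)$. So $(y_j,p_j)$ is within
$O(\eta)$ of $\Lambda_j$. In the remaining case $e^{p_j}\leq e^{g_j^++\eta}=O(\sqrt\eta)$.
Then the point of $\Lambda_j$ with second coordinate $p_j$ is within $O(\sqrt\eta)$ of
$(y_j,p_j)$. For small $\eta$ this contradicts non-stationarity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Relation}]
Let $N$ be a multiple of $2Q$ for which Proposition \ref{Recursion} holds for all the
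data. Let $\mathcal M$ be the field of functions of $X$ which are meromorphic near
$(0,\infty)$. For $t\in N\Z_{\geq0}$ consider the vector
\[{\mathbf I}_t=\big(I^\D_K(X+t)\big)_{\D,\;K\geq K_1}\]
with entries in $\mathcal M$. The recursions for these vectors do not depend on $t$.
For $K_1$ large, their leading coefficients are non-zero in $\mathcal M$ for all
$K\geq K_1$. So the ${\mathbf I}_t$ span a space of finite dimension $R$ over
$\mathcal M$.

Replacing every $t$ by $t+N$ translates all minors of the matrix $({\mathbf I}_t)$, and
so does not change its rank. Hence the ${\mathbf I}_t$ with $t>0$ already span this
space. Choose a basis ${\mathbf I}_{t_1},\dots,{\mathbf I}_{t_R}$ among them and write
\[{\mathbf I}_0=\sum_ic_i(X)\,{\mathbf I}_{t_i}.\]
By Cramer's rule, each $c_i$ is a linear combination of $R$ fixed entries
$I_K^\D(X)$ of ${\mathbf I}_0$. The coefficients are rational expressions in entries of
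the ${\mathbf I}_{t_i}$. Since $t_i>0$, these coefficients are meromorphic at $X=0$. By
Proposition \ref{Decay}, the $c_i$ have no poles on some interval $(0,X_0)$ and
satisfy $|c_i(X)|\leq e^{-c/X}$ there.

We may assume $X_0<1/(2K_1+1)$. Given $r/m<X_0$, take the entry with $2K+1=m$, multiply
by $(X-r/m)^{|J|}$ and let $X\to r/m$. The $t_i$ are even, so Proposition \ref{Pinch}
gives the same constant $\kappa$ in every term.
\end{proof}

\section{Stationary points and Fenchel-Nielsen coordinates}\label{sec4}

\begin{theorem}\label{Nonstat}
If $\phi$ has a pseudo-Anosov piece, then the data of Proposition \ref{Data} are
non-stationary.
\end{theorem}

Fix one of the data. Write $\ch(x)=2\cosh x$ and $\sh(x)=2\sinh x$. Let $g_j$ now
denote $\log\ch$ for regular $j$ and $\log|\sh|$ for singular $j$. Let $V$ be the
linear space parallel to $L=0$. It has a coordinate $l$ for each color and a
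coordinate $u$ for each index $z$. In an $S$-move, $h$ denotes the coordinate
corresponding to $p$. The symbols $T_i$ and $Q_j$ now denote the same linear forms as
before, in the $l$'s, and we put $Q_0=0$. On $V$ consider
\[W=\sum_{j\text{ not free}}\int_0^{y_j}g_j-2G_2,\]
where $G_2$ is the quadratic part of $G$. We give half of the terms of each pair of
pants to the move which creates it and half to the move which removes it. Then $W$ is
the sum of a term $-fl^2/2$ for each curve and a function $W_\mu$ for each move $\mu$.

Let $\mathsf C$ and $\mathsf H$ be the odd primitives of $\log\ch$ and $\log|\sh|$. For a
pair of pants put
$\Pi(l,l',l'')=\mathsf C(T-l)+\mathsf C(T-l')+\mathsf C(T-l'')-\mathsf C(T)$, where $T$
is the half sum. For an $F$-move with $z=-2$ we have
\[W_\mu=\sum_{j=0}^3\mathsf H(u-Q_j)+\sum_{i=1}^4\mathsf C(T_i-u)+\frac12\sum_{i=1}^4\Pi_i.\]
For an $S$-move with $z=0$ we have
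\begin{align*}
W_\mu={}&\mathsf C(u+h)+\mathsf C(u+h-l_a)+\mathsf H(l_a-u)-\mathsf H(u)-\mathsf C(h)\\
&-l_b(l_a-h-2u)+\tfrac12\Pi(l_a,l_a,2h)-\tfrac12\Pi(l_b,l_b,2h).
\end{align*}
For the other choice of $z$, the functions $\mathsf C$ and $\mathsf H$ are interchanged in
the terms containing $u$. In all formulas for derivatives this amounts to replacing
$u$ by $u+i\pi/2$ in the arguments of $\ch$ and $\sh$. So we treat both choices at
once, by allowing $e^{2u}$ to be any non-zero real number.

We describe hyperbolic structures by Fenchel-Nielsen coordinates $(l,\theta)$, where
$l$ is half the length and $\theta$ is half the twist. A Dehn twist then adds $l$ to
$\theta$. We allow $l<0$, with the convention that $(l,\theta)$ and $(-l,-\theta)$
describe the same structure. All our decompositions are preserved by $\iota$, and we
normalize the twists so that $\iota$ acts by $\theta\mapsto-\theta$. Twists are measured
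between base points on the two sides of a curve. Each base point is the foot of a
common perpendicular in the adjacent pair of pants.

Let $\Sigma_\mu$ be the four-holed sphere or one-holed torus of a move. We consider it
as a surface in its own right, with independent boundary lengths. Let $\theta$ and
$\theta'$ be the twists before and after the move. For a boundary curve $k$, the
difference $\theta_k-\theta_k'$ measures the displacement of the base point, so it
depends only on the structure on $\Sigma_\mu$. On the \Teim space of $\Sigma_\mu$ put
\[\omega=\theta_{\rm old}\,dl_{\rm old}-\theta'_{\rm new}\,dl_{\rm new}
+\sum_{k}(\theta_k-\theta_k')\,dl_k.\]
This form is closed by Wolpert's formula \cite{Wo}, and $\iota^*\omega=-\omega$.

\begin{proposition}\label{Move}
Suppose $\partial_uW_\mu=0$ at a point where $\varsigma_jy_j>0$ for the singular
variables of $\mu$ and where no $l_k$ vanishes. Then there is a hyperbolic structure on
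$\Sigma_\mu$ with half lengths $|l_k|$, at which the coefficients of $\omega$ are the
numbers $\partial W_\mu/\partial l_k$.
\end{proposition}

\begin{proof}
{\em The $F$-move.} By the sign conditions, $\partial_uW_\mu=0$ says that
\begin{equation}\label{critF}
Y:=\frac{\ch(u-T_1)\ch(u-T_2)}{\sh(u-Q_2)\sh(u-Q_3)}
=\frac{\sh(u)\sh(u-Q_1)}{\ch(u-T_3)\ch(u-T_4)}>0.
\end{equation}
Put $\theta_3=\partial W_\mu/\partial l_3$. Then $e^{2\theta_3}=Y\sqrt{B_+/B_-}$, where
\begin{align*}
B_+&=\ch(T_1-l_1)\ch(T_1-l_2)\ch(T_2-l_4)\ch(T_2-l_5),\\
B_-&=\ch(T_1)\ch(T_1-l_3)\ch(T_2)\ch(T_2-l_3).
\end{align*}
Write $\ch_k=\ch(l_k)$, $\sh_3=\sh(l_3)$ and
$\xi_\pm=e^{\pm(2u-Q_1)}(1-Ye^{\mp l_6})$. The two equations for $Y$ become
\begin{align*}
\xi_++\xi_-&=A:=\ch(Q_1)+Y\ch(T_3-T_4),\\
-\xi_+e^{-l_3}-\xi_-e^{l_3}&=A':=\ch(T_1-T_2)+Y\ch(Q_2-Q_3).
\end{align*}
Hence $A^2+A'^2+\ch_3AA'=-\sh_3^2\,\xi_+\xi_-=\sh_3^2(Y\ch_6-1-Y^2)$. We expand this in
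powers of $Y$, using
\[\ch(x)^2+\ch(y)^2+\ch(z)^2+\ch(x)\ch(y)\ch(z)-4=\prod\ch\big(\tfrac{x\pm y\pm z}2\big).\]
The result is
\[\ch_6\sh_3^2=2(\ch_1\ch_5+\ch_2\ch_4)+\ch_3(\ch_1\ch_4+\ch_2\ch_5)+B_+Y+B_-/Y.\]
The last two terms add up to $\sqrt{B_+B_-}\,\ch(2\theta_3)$. This is the classical
formula for the length of the new curve in the old Fenchel-Nielsen coordinates
\cite{O}, \cite[Chapter 3]{Bu}. So the structure with twist $\theta_3$ has the required
lengths.

Conversely, fix the signs of the $l_k$ and take any hyperbolic structure. Its twist
determines $Y$, and the linear equations determine $\xi_\pm$, with $\xi_+\xi_-<0$. This
gives a unique solution $e^{2u}$ of (\ref{critF}), depending analytically on the
structure. Thus $dW_\mu$ pulls back to a closed form
$\omega'=\sum_k(\partial W_\mu/\partial l_k)\,dl_k$ on \Teim space.

We check that $\iota^*\omega'=-\omega'$. A generic structure and its mirror image give
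the two roots $u_1,u_2$ in the factorization
\[\prod_j\sh(u-Q_j)-\prod_i\ch(u-T_i)=\kappa\,\sh(u-u_1)\sh(u-u_2).\]
Putting $u=Q_j$ and $u=T_i+i\pi/2$, we get
\[|\kappa\,\sh(Q_j-u_1)\sh(Q_j-u_2)|=\prod_i\ch(Q_j-T_i),\qquad
|\kappa\,\ch(T_i-u_1)\ch(T_i-u_2)|=\prod_j\ch(Q_j-T_i).\]
These give $|Y(u_1)Y(u_2)|=B_-/B_+$, so the two values of $\partial W_\mu/\partial l_3$
are opposite. The function $W_\mu$ has the symmetry of a tetrahedron, so the same
computation applies to every $l_k$.

{\em The $S$-move.} Applying $\iota$ if necessary, we may assume that $a$ is the old
curve. By the sign conditions the equation is
\begin{equation}\label{critS}
\ch(u+h)\ch(u+h-l_a)-e^{-2l_b}\sh(u)\sh(l_a-u)=0.
\end{equation}
Put $Y=e^{-l_b}\sh(l_a-u)/\ch(u+h-l_a)$, so that $1/Y=e^{-l_b}\sh(u)/\ch(u+h)$. With
$\theta_a=\partial W_\mu/\partial l_a$ we have
$e^{\theta_a}=|Y|\sqrt{\ch(l_a-h)/\ch(l_a+h)}$. The identity
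\begin{multline*}
\ch(l-h)\sh(l-u)\ch(u+h)+\ch(l+h)\sh(u)\ch(u+h-l)\\
=\sh(l)\big(\ch(u+h)\ch(u+h-l)+\sh(u)\sh(l-u)\big)
\end{multline*}
gives $\ch(l_a-h)Y+\ch(l_a+h)/Y=\ch(l_b)\sh(l_a)$. That is,
\[\ch(l_b)\,|\sh(l_a)|=\ch(\theta_a)\sqrt{\ch(l_a+h)\ch(l_a-h)}.\]
This is the classical formula for a one-holed torus with boundary length $4|h|$.

The left side of (\ref{critS}) factors as $\kappa\,\sh(u-u_1)\sh(u-u_2)$. Comparing the
coefficients of $e^{\pm2u}$ gives
\[e^{2(u_1+u_2)}=e^{2l_a-2h}\frac{\ch(l_b-h)}{\ch(l_b+h)},\qquad
\kappa^2=e^{-2l_b}\ch(l_b+h)\ch(l_b-h).\]
Since $Y$ is a real M\"obius function of $e^{2u}$, the two roots correspond to the two
values of $Y$, that is, to a structure and its mirror image. So we again get a closed
form $\omega'$ on \Teim space. Evaluating the factorization at the zeros of $\ch(u+h)$
and $\ch(u+h-l_a)$ gives
\[\prod_{i=1,2}|\ch(u_i+h)\ch(u_i+h-l_a)|=\kappa^{-2}e^{-4l_b}\ch(h)^2\ch(l_a+h)\ch(l_a-h).\]
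These formulas say that $\partial W_\mu/\partial l_b$ and $\partial W_\mu/\partial h$
take opposite values at $u_1$ and $u_2$. So $\iota^*\omega'=-\omega'$ here as well.

{\em Conclusion.} In both cases $\omega-\omega'$ is closed and has no
$dl_{\rm old}$-term. So it has a primitive which is constant along the twist flow of
the new curve. Each flow line is preserved by $\iota$, so the primitive is
$\iota$-invariant. But $\iota$ reverses the sign of its differential. Hence
$\omega=\omega'$. The $dl_k$ are independent on a dense set, so the coefficients agree.
\end{proof}

We need two facts about hyperbolic lengths.

\begin{lemma}\label{Lip}
Fix a pants decomposition of a surface, possibly with boundary. Let $\gamma$ be a simple
closed curve, or a simple arc whose endpoints are at prescribed signed distances from
the base points. Consider the structures for which the curves of the decomposition
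and of the boundary met by $\gamma$ have $l\geq\varepsilon$. On these, the length of
$\gamma$ is a Lipschitz function of the Fenchel-Nielsen coordinates and the prescribed
distances.
\end{lemma}

\begin{proof}
The length is the minimum, over the positions of the crossing points, of a sum of
lengths of arcs in pairs of pants. So it is enough to treat one such arc. It lifts to
a segment between two lines at some distance $w$. If its ends are at signed distances
$s,s'$ from their common perpendicular, its length $\ell$ satisfies
\[\cosh\ell=(\cosh w-1)\cosh s\cosh s'+\cosh(s-s').\]
Thus $\ell$ is $1$-Lipschitz in each of $s$, $s'$ and $\log(\cosh w-1)$. Let $l,l',l''$
be the half lengths of the boundary. For an arc from the first boundary curve to the
second, respectively to itself, we have
\[\cosh w-1=\frac{\cosh l''+\cosh(l-l')}{\sinh l\sinh l'},\qquad
\sinh^2\frac w2=\frac{\cosh^2l'+\cosh^2l''+2\cosh l\cosh l'\cosh l''}{\sinh^2l}.\]
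The logarithms of these are Lipschitz in the stated range. In the second case the foot
of the perpendicular is at distance $\operatorname{arcsinh}(\cosh l'/\sinh\frac w2)$
from the foot of a seam, and this is Lipschitz too.
\end{proof}

\begin{lemma}\label{Flare}
Let $\gamma$ be a non-peripheral essential simple closed curve in a pseudo-Anosov piece
of $\phi$. Then there is an integer $i$ such that
$3\ell_X(\gamma)\leq\ell_X(\phi^i\gamma)+\ell_X(\phi^{-i}\gamma)$ for every hyperbolic
structure $X$ on $\Sigma$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ preserves the piece. Choose three disjoint simple closed
curves homotopic to $\gamma$, each made of finitely many segments of non-singular leaves
of the two invariant foliations. In a fixed hyperbolic metric they give three such
curves in the union of the two invariant geodesic laminations. The geodesics
$\phi^{\pm i}\gamma$ accumulate on all leaves of these laminations \cite{CB}. So for large
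$i$ their union also contains three disjoint simple closed curves homotopic to $\gamma$.
The union of two simple closed geodesics is independent of the metric up to isotopy.
Hence the same holds in $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Nonstat}]
Suppose there is a sequence of points $y$ for which all the distances from
$(y_j,p_j(y))$ to $\Lambda_j$ are $o(1)$. For non-free $j$, choose a point
$(y_j^*,g_j(y_j^*))$ of $\Lambda_j$ at distance $o(1)$. The conditions for the free
indices say that $y^*$ is within $o(1)$ of a point of $V$. We may assume that the
coordinates $l$ of this point are non-zero. The other conditions say that
\begin{equation}\label{approx}
\sum_jg_j(y_j^*)\,dy_j-2\,dG_2=o(1)\qquad\text{on }V.
\end{equation}

We first correct each move separately, so that Proposition \ref{Move} applies to it. All
$y_j^*$ and $g_j(y_j^*)$ will change by $o(1)$. Note that $\log\ch$ is $1$-Lipschitz, so
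the regular variables may be moved freely by $o(1)$.

In an $F$-move, the eight variables containing $u$ have sum $o(1)$. Change a regular one
to make the sum zero. They then come from unique values of $u,l_1,\dots,l_6$. By
(\ref{approx}) we have $\partial_uW_\mu=o(1)$, and up to sign this derivative is the sum
of the four singular $g_j$ minus the sum of the four regular ones. Pick a regular
variable $y'$. Two singular variables are positive and two are negative, so one of
them, $y''$, satisfies $y'y''\geq0$. Vary $\log|\sh(y'')|$, keeping $y'+y''$ fixed. Then
$y''$ varies at rate at most $1$, and $\partial_uW_\mu$ varies at the rate
$\pm(1+\tanh y'\tanh y'')$. So a variation of size $o(1)$ makes $\partial_uW_\mu=0$.
This also shows that the solutions form a $6$-manifold. It has at most two points over
each $(l_1,\dots,l_6)$, so an arbitrarily small further change makes all $l_k$ non-zero.

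In an $S$-move, the four variables containing $u$ satisfy one linear relation up to
$o(1)$. We correct it by changing a regular variable. They then determine $u$, $l_a$ and
$h$, and we may assume $h\neq0$. We redefine $l_b$ by the equation $\partial_uW_\mu=0$.
The sign conditions show that $l_a$ and $l_b$ are non-zero.

Proposition \ref{Move} now gives a hyperbolic structure $X_\mu$ on each $\Sigma_\mu$. We
assign twists to each curve of the sequence as follows. When it is created by $\mu$, it
gets the twist $\theta'_{\rm new}$ of $X_\mu$. Whenever it lies on the boundary of a move,
we add the number $\theta_k'-\theta_k$ of that move. At each Dehn twist in the curve we
add $\pm l$. The $dl$-component of (\ref{approx}) says precisely that, when the curve is
removed by a move, its twist agrees with the twist $\theta_{\rm old}$ of that move up to
$o(1)$. Together with the coordinates $l$ of our point of $V$, these twists define a
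cyclic sequence of hyperbolic structures $X_i$ on $\Sigma$, one after each step. At a twist
step, $X_{i+1}$ is the image of $X_i$ under the Dehn twist.

Pass to a subsequence along which the length of every simple closed curve in every $X_i$
has a limit in $[0,\infty]$. Let $\cN_i$ be the set of curves whose length in $X_i$ tends to
zero. By the collar lemma it is a multicurve. Consider a move $\mu$ from $X_i$ to $X_{i+1}$.
Suppose $\gamma$ is a simple closed curve which crosses no curve of the two decompositions
with $l\to0$. Then
\begin{equation}\label{step}
\ell_{X_{i+1}}(\gamma)=\ell_{X_i}(\gamma)+o(1).
\end{equation}
Indeed, the two structures agree outside $\Sigma_\mu$. Inside $\Sigma_\mu$ we compare each
of them with $X_\mu$ by Lemma \ref{Lip}. The displacement of the base points on
$\partial\Sigma_\mu$ is exactly compensated by the change of the twists.

If the new curve has $l\to0$, then the old one does not, by the collar lemma in $X_\mu$. In
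that case (\ref{step}) applies to the new curve, which therefore lies in $\cN_i$. So all
curves of the two decompositions with $l\to0$ lie in $\cN_i$. Hence (\ref{step}) holds for
every $\gamma$ which does not cross $\cN_i$. It follows that $\cN_i\subset\cN_{i+1}$, and by
symmetry these sets are equal.

Going once around the sequence, we find that $\phi$ preserves $\cN_0$, and that
$\ell_{X_0}(\phi\gamma)=\ell_{X_0}(\gamma)+o(1)$ whenever $\gamma$ does not cross $\cN_0$. An
invariant multicurve does not meet the interior of a pseudo-Anosov piece. So for $\gamma$ as
in Lemma \ref{Flare} we get $3\ell_{X_0}(\gamma)\leq2\ell_{X_0}(\gamma)+o(1)$. This means
$\gamma\in\cN_0$, which is a contradiction.
\end{proof}

\section{Proof of theorems \ref{Main} and \ref{Growth}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{Growth}]
Take the data and the integer $N$ of Proposition \ref{Data}. We may assume that $4r_0$
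divides $N$. If $m\equiv1\pmod N$, then $m$ is prime to every $r_0+tm$, and
$Z_\phi(r_0,m)=Z_\phi(r_0,1)$. By Theorem \ref{Nonstat} the data are non-stationary, so
Theorem \ref{Relation} applies to them. Multiply its relations by the constants
$\kappa_\D$ and add. For large $m$ this gives
\[|Z_\phi(r_0,1)|\leq m^Ce^{-cm/r_0}\sum_{i=1}^R|Z_\phi(r_0+t_im,m)|.\]
The left side is a non-zero constant, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Write the progression as $k+2=r_0+jQ$, $j\geq0$, with $r_0\geq3$. Every unitary matrix has a
positive power with non-zero trace. So, replacing $\phi$ by a power, we may assume
$Z_\phi(r_0,1)\neq0$.

Suppose $\rho_k(\phi)$ has finite order. The determinant of our lift is a root of unity, so
all its eigenvalues are roots of unity. Hence $|Z_\phi(r,m)|\leq r^{3g-3}$ for all $m$. By
Theorem \ref{Growth}, for every large $m\equiv1\pmod N$ this bound fails at one of the values
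$r=r_0+t_im$. These values lie in the progression, and each of them arises from at most $R$
values of $m$. So the levels at which $\rho_k(\phi)$ has infinite order have lower density at
least $1/(NR\max_it_i)$.
\end{proof}

The proof shows that at these levels a Galois conjugate of the lift of $\rho_k(\phi)$ has an
eigenvalue of modulus at least $e^{ck}$, for some $c>0$.

\section{The formulation for $SO(3)$ and for surfaces with boundary}\label{sec6}

The conjecture is often stated for the $SO(3)$ theory at odd $r$, and for surfaces whose
boundary components carry colors, as in \cite{DK} and \cite{D}. Our result holds in this
setting too.

\begin{theorem}
Let $\phi$ be a mapping class of a compact oriented surface of negative Euler characteristic,
which fixes the boundary pointwise and has a pseudo-Anosov piece. Then every infinite
arithmetic progression of integers $r$ contains a set of positive lower density on which
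$\phi$ has infinite order in the quantum $SU(2)$ representation, for some coloring of the
boundary. The same holds for $SO(3)$ and progressions of odd integers.
\end{theorem}

\begin{proof}
For a closed surface and odd $r$, the $SU(2)$ representation is the tensor product of the
$SO(3)$ representation and a representation with finite image \cite[Theorem 1.5]{BHMV}. So
the closed case follows from Theorem \ref{Main}.

In general we argue as in \cite{D}. Glue a one-holed torus to each boundary component, and
extend $\phi$ by the identity. The extension has a pseudo-Anosov piece. Lift $\phi$ using a
word in Dehn twists of the original surface. The operator of the extension is then a direct
sum of copies of the operators of $\phi$ for the various boundary colorings. If it has infinite
order, so does one of the summands. The determinant of this summand is a root of unity, so its
projective order is infinite as well.
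\end{proof}

\begin{thebibliography}{LMSWY}

\bibitem[A1]{A1} J.~E. Andersen, {\em Asymptotic faithfulness of the quantum $SU(n)$
representations of the mapping class groups}, Ann. of Math. {\bf 163} (2006), 347--368.

\bibitem[A2]{A2} J.~E. Andersen, {\em The Nielsen-Thurston classification of mapping classes is
determined by TQFT}, J. Math. Kyoto Univ. {\bf 48} (2008), 323--338.

\bibitem[AK]{AK} J.~E. Andersen and R. Kashaev, {\em A TQFT from quantum Teichm\"uller theory},
Comm. Math. Phys. {\bf 330} (2014), 887--934.

\bibitem[AMU]{AMU} J.~E. Andersen, G. Masbaum and K. Ueno, {\em Topological quantum field theory
and the Nielsen-Thurston classification of $M(0,4)$}, Math. Proc. Cambridge Philos. Soc.
{\bf 141} (2006), 477--488.

\bibitem[AU]{AU} J.~E. Andersen and K. Ueno, {\em Construction of the Witten-Reshetikhin-Turaev
TQFT from conformal field theory}, Invent. Math. {\bf 201} (2015), 519--559.

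\bibitem[BHMV]{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, {\em Topological quantum
field theories derived from the Kauffman bracket}, Topology {\bf 34} (1995), 883--927.

\bibitem[Bu]{Bu} P. Buser, {\em Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CB]{CB} A. Casson and S. Bleiler, {\em Automorphisms of surfaces after Nielsen and
Thurston}, Cambridge University Press, 1988.

\bibitem[CY]{CY} Q. Chen and T. Yang, {\em Volume conjectures for the Reshetikhin-Turaev and the
Turaev-Viro invariants}, arXiv:1503.02547.

\bibitem[D]{D} R. Detcherry, {\em The Andersen-Masbaum-Ueno conjecture for the derived subgroup of
the Johnson kernel}, arXiv:2603.29397.

\bibitem[DK]{DK} R. Detcherry and E. Kalfagianni, {\em Quantum representations and monodromies of
fibered links}, arXiv:1711.03251.

\bibitem[EJ]{EJ} J.~K. Egsgaard and S.~F. J{\o}rgensen, {\em The homological content of the Jones
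representations at $q=-1$}, J. Knot Theory Ramifications {\bf 25} (2016).

\bibitem[FWW]{FWW} M. Freedman, K. Walker and Z. Wang, {\em Quantum $SU(2)$ faithfully detects
mapping class groups modulo center}, Geom. Topol. {\bf 6} (2002), 523--539.

\bibitem[GK]{GK} S. Garoufalidis and R. Kashaev, {\em Evaluation of state integrals at rational
points}, Commun. Number Theory Phys. {\bf 9} (2015), 549--582.

\bibitem[GZ]{GZ} S. Garoufalidis and D. Zagier, {\em Knots, perturbative series and quantum
modularity}, SIGMA {\bf 20} (2024).

\bibitem[GR]{GR} G. Gasper and M. Rahman, {\em Basic hypergeometric series}, second edition,
Cambridge University Press, 2004.

\bibitem[H]{H} A. Hatcher, {\em On triangulations of surfaces}, Topology Appl. {\bf 40} (1991), 189--194.

\bibitem[KL]{KL} L. Kauffman and S. Lins, {\em Temperley-Lieb recoupling theory and invariants of
$3$-manifolds}, Princeton University Press, 1994.

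\bibitem[Ki]{Ki} A. Kirillov, Jr., {\em On an inner product in modular tensor categories},
J. Amer. Math. Soc. {\bf 9} (1996), 1135--1169.

\bibitem[LMSWY]{LMSWY} T. Liu, S. Ming, X. Sun, B. Wu and T. Yang, {\em Asymptotics of $b$-$6j$
symbols and anti-de Sitter tetrahedra}, arXiv:2511.20953.

\bibitem[MP]{MP} J. March\'e and T. Paul, {\em Toeplitz operators in TQFT via skein theory},
arXiv:1108.0629.

\bibitem[MS]{MS} J. March\'e and R. Santharoubane, {\em Asymptotics of quantum representations of
surface groups}, arXiv:1607.00664.

\bibitem[MY]{MY} J. Murakami and M. Yano, {\em On the volume of a hyperbolic and spherical
tetrahedron}, Comm. Anal. Geom. {\bf 13} (2005), 379--400.

\bibitem[O]{O} T. Okai, {\em Effects of a change of pants decompositions on their Fenchel-Nielsen
coordinates}, Kobe J. Math. {\bf 10} (1993), 215--223.

\bibitem[R]{R} S. Ruijsenaars, {\em First order analytic difference equations and integrable quantum
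systems}, J. Math. Phys. {\bf 38} (1997), 1069--1146.

\bibitem[S]{S} R. Santharoubane, {\em Limits of the quantum $SO(3)$ representations for the one-holed
torus}, arXiv:1202.1813.

\bibitem[TV]{TV} J. Teschner and G. Vartanov, {\em $6j$ symbols for the modular double, quantum
hyperbolic geometry, and supersymmetric gauge theories}, arXiv:1202.4698.

\bibitem[Th]{Th} W. Thurston, {\em On the geometry and dynamics of diffeomorphisms of surfaces},
Bull. Amer. Math. Soc. {\bf 19} (1988), 417--431.

\bibitem[W]{W} C. Wheeler, {\em Quantum modularity for a closed hyperbolic $3$-manifold},
arXiv:2308.03265.

\bibitem[WZ]{WZ} H. Wilf and D. Zeilberger, {\em An algorithmic proof theory for hypergeometric
(ordinary and ``$q$'') multisum/integral identities}, Invent. Math. {\bf 108} (1992), 575--633.

\bibitem[Wo]{Wo} S. Wolpert, {\em On the Weil-Petersson geometry of the moduli space of curves},
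Amer. J. Math. {\bf 107} (1985), 969--997.

\bibitem[Z]{Z} D. Zagier, {\em Quantum modular forms}, in: Quanta of Maths, Clay Math. Proc.
{\bf 11} (2010), 659--675.

\end{thebibliography}

\end{document}
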